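\documentclass[11pt]{amsart}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,mathrsfs,booktabs,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\KK}{\mathbb K}\newcommand{\kk}{\Bbbk}
\newcommand{\OO}{\mathcal O}\newcommand{\K}{\mathcal K}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\RF}{\mathscr F}\newcommand{\RR}{\mathscr R}\newcommand{\YY}{\mathscr Y}
\newcommand{\GG}{\mathsf G}\newcommand{\HB}{\mathsf H_B}
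\newcommand{\mm}{\boldsymbol m}\newcommand{\mmu}{\boldsymbol\mu}
\newcommand{\Quot}{\operatorname{Quot}}\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\ch}{\operatorname{ch}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}\newcommand{\RHom}{R\mathcal H\!om}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\intvir}[1]{\int_{[#1]^{\vir}}}
\title[Quot schemes on surfaces in every rank]
{Algebraicity of descendent series for Quot schemes on surfaces in every rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
On a smooth projective complex surface $S$ with $p_g=0$, the Quot schemes of
rank $r$ quotients of $\OO_S^{\oplus N}$ have virtual classes for all $r$. For
$r=0$, Anderson proved that their cohomological descendent series are rational.
Oprea and Pandharipande proposed the study of positive rank, and asked how Quot
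schemes are related to Vafa--Witten theory. We prove that the cohomological and
$K$-theoretic series are algebraic in every rank, and lie in an explicit field
depending only on $N$ and $r$. They are rational if $r=0$ or $2r\geq N$. In
every other rank rationality fails, already for virtual Euler characteristics,
and the cohomological series generate the whole field. For $N=2r$ we locate the
poles and prove a functional equation under $q\mapsto q^{-1}$. Finally, we show
that the theory in positive rank contains the virtual intersection numbers of
moduli spaces of stable sheaves of coprime rank and degree, and in particular
their Vafa--Witten Euler characteristics.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem in higher rank}
Let $S$ be a smooth connected projective surface over $\C$, with canonical
bundle $\omega$ and $K_S=c_1(\omega)$. Fix integers $0\leq r<N$ and a class
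$\beta\in H^2(S,\Z)$. Let $\Quot_n$ be the scheme of exact sequences
\[
 0\to K\to\OO_S^{\oplus N}\to Q\to0,\qquad
 \rk Q=r,\quad c_1(Q)=\beta,\quad\chi(Q)=n,
\]
with universal kernel $\K$ and quotient $\cQ$. We write $k=N-r$ for the rank of
the kernel. If $r=0$ or $p_g(S)=0$, then $\Quot_n$ has a virtual class of
dimension
\begin{equation}\label{eq:vd}
 (N-2r)n+\beta^2-rK_S\cdot\beta+r^2\chi(\OO_S).
\end{equation}
For a descendent $\tau$ (Definition~\ref{def:desc}) we consider the series
\begin{align*}
 Z^{0}_\tau(q)&=\sum_nq^n\intvir{\Quot_n}\tau,\qquad\qquad
 Z^{\mathrm e}_\tau(q)=\sum_nq^n\intvir{\Quot_n}\tau\,c(T^{\vir}),\\
 Z^{K}_\tau(q)&=\sum_nq^n\,\chi^{\vir}\bigl(\Quot_n,\tau\otimes
   \Lambda_{-y}\Omega^{\vir}\bigr).
\end{align*}
In the last one $\tau$ is a $K$-theoretic descendent, and $y$ is an
indeterminate or zero. The coefficients of $Z^{\mathrm e}_1$ are the virtual
Euler characteristics.

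For $r=0$, rationality of $Z^{\mathrm e}_\tau$ was conjectured in
\cite{OP,JOP}, and that of $Z^K_\tau$ in \cite{Lim,AJLOP}.
Table~\ref{tab:known} lists the main results in the literature. The virtual
class in positive rank was noticed by Schultheis \cite{Sch} for del Pezzo
surfaces. Oprea and Pandharipande extended it to all surfaces with $p_g=0$ and
left the resulting theory open \cite[Section~1.11]{OP}. They also asked for the
precise relation between the Quot scheme theory of surfaces and Vafa--Witten
theory \cite[Question~26]{OP}. Quot schemes with a kernel or quotient of rank
one have been studied in connection with strange duality \cite{BGJ,GL}.

\begin{table}[ht]
\centering
\begin{tabular}{@{}lll@{}}
\toprule
series & hypothesis & reference\\
\midrule
$Z^{\mathrm e}_\tau$ & $\beta=0$, or $N=1$ and $S$ simply connected
  & \cite{OP,JOP}\\
$Z^{\mathrm e}_\tau$, $Z^K_\tau$ & $\beta=0$ or $p_g>0$ & \cite{Lim,AJLOP}\\
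$Z^{\mathrm e}_\tau$ & none & \cite{And}\\
\bottomrule
\end{tabular}
\medskip
\caption{Earlier rationality theorems. All concern $r=0$.}\label{tab:known}
\end{table}

Let $\kk$ be a field of characteristic zero and let $c\in\kk$. If $2r<N$, the
polynomial
\begin{equation}\label{eq:trinomial}
 t^{N-2r}(ct-1)^r-q
\end{equation}
has a unique monic factor $\varphi\in\kk[[q]][t]$ congruent to $t^{N-2r}$
modulo $q$. The \emph{root field} $\RF_{N,r}(c)\subset\kk((q))$ is the field
generated over $\kk(q)$ by the coefficients of $\varphi$. For $2r\geq N$ we put
$\RF_{N,r}(c)=\kk(q)$.

\begin{theorem}[Algebraicity]\label{thm:main}
Assume $p_g(S)=0$ or $r=0$. For all $N$, $\beta$ and $\tau$,
\[
 Z^{\mathrm e}_\tau\in\RF_{N,r}(2),\qquad Z^K_\tau\in\RF_{N,r}(1+y),
\]
over $\kk=\Q$ and $\kk=\Q(y)$ respectively. Hence both series are rational if
$r=0$ or $2r\geq N$. If $0<2r<N$ they are algebraic, of degree dividing
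\begin{equation}\label{eq:degree}
 \binom{k/d}{r/d}^{d},\qquad d=\gcd(N,r).
\end{equation}
\end{theorem}

The case $r=0$ consists of the theorem of \cite{And} and its $K$-theoretic
analogue, which includes \cite[Conjecture~3]{AJLOP}. In the intermediate ranks
neither the field nor the degree can be reduced.

\begin{theorem}[Sharpness]\label{thm:sharp}
Let $0<2r<N$, $\beta=0$ and $p_g(S)=h^1(\OO_S)=0$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.2em]
\item If $K_S^2\neq0$, the series $Z^{\mathrm e}_\tau$ generate $\RF_{N,r}(2)$
over $\Q(q)$, and one of them has degree exactly \eqref{eq:degree}.
\item For all but finitely many values of $K_S^2$, the series $Z^{\mathrm e}_1$
of virtual Euler characteristics is irrational.
\end{enumerate}
\end{theorem}

So the rationality conjecture of Oprea and Pandharipande extends to rank $r$
quotients if and only if $r=0$ or $2r\geq N$. For $2r>N$ the series are Laurent
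polynomials, by \eqref{eq:vd}. For $N=2r$ the virtual dimension does not depend
on $n$, as for stable pairs on a threefold, and the analogy goes further. Let
$\tau\mapsto\tau^*$ be the substitution
\begin{equation}\label{eq:star}
 \ch_j(\K\otimes\omega)\longmapsto(-1)^{j+1}\ch_j(\K\otimes\omega)
 \qquad(j\geq1).
\end{equation}

\begin{theorem}[The middle rank]\label{thm:middle}
Let $p_g(S)=0$ and $N=2r$. Then $Z^0_\tau$ is a rational function whose only
possible poles in $\C$ are $0$ and $(-1)^r$, and
\[
 Z^0_{\tau^*}(q^{-1})=q^{-\nu}Z^0_\tau(q),\qquad
 \nu=2r\chi(\OO_S)+rK_S^2-3K_S\cdot\beta .
\]
\end{theorem}

The last theorem relates Quot schemes to gauge theory. Let $H$ be ample, and
let $\mathsf M$ be the moduli space of slope stable torsion-free sheaves of
rank $k\geq1$ with fixed $c_1$ and $c_2$, where $\gcd(k,c_1\cdot H)=1$. It is
projective, and it has a virtual class and a universal sheaf $\cF$. Call a
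descendent \emph{normalized} if it is unchanged when the sheaf is tensored with
a line bundle from the base. Let $\OO_S(1)$ be a very ample multiple of $H$.

\begin{theorem}[Stable sheaves from Quot schemes]\label{thm:VW}
Let $p_g(S)=0$. Take $d$ sufficiently large, and then $N$ sufficiently large.
Let $\Quot$ be the Quot scheme of $\OO_S^{\oplus N}$ whose kernels have the
rank and Chern classes of $F(-d)$, for $F\in\mathsf M$. Write
$N\chi(F(-d),\OO_S)-1=ka+b$ with $0\leq b<k$, and let $p\in S$. Then for every
normalized descendent $\tau$ whose degree is the virtual dimension of
$\mathsf M$,
\[
 \intvir{\mathsf M}\tau(\cF(-d))
 =\frac1{k^{b}}\intvir{\Quot}\tau(\K)\,c_k(\K_p^\vee)^a\,c_1(\K_p^\vee)^b .
\]
\end{theorem}

This covers the algebraic Donaldson invariants and the virtual Euler
characteristic of $\mathsf M$. When $h^1(\OO_S)=0$, the latter is up to sign
the instanton part of the Vafa--Witten invariant \cite{TT,GK}, and it is the
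whole invariant if $K_S\cdot H<0$. Theorem~\ref{thm:VW} thus answers the
question of Oprea and Pandharipande for these invariants. It is the analogue
for surfaces of a theorem of Marian for curves \cite{Mar}.

\subsection{Where the difficulty lies}
Torus localization leads to $k$ roots of an equation in $q$. For $r=0$ these
are all the roots, and they become rational in $q^{1/N}$ in the nonequivariant
limit. The proof in \cite{And} can therefore adjoin the roots one at a time,
together with their translates under $q\mapsto\xi q$ for all roots of unity
$\xi$, and can leave finitely many lengths uncomputed.

In positive rank only some of the roots occur, and the sharp field depends on
knowing that the answer is \emph{symmetric} in them. The translates would
produce spurious branch points and poles. A functional equation also requires
every coefficient. We therefore prove an exact formula
(Proposition~\ref{prop:residue-form}), valid for all lengths, in which neither
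roots of unity nor the labelling of the roots appear.

\subsection{How irrationality arises in the simplest case}
Take $N=3$, $r=1$, $\beta=0$, $S$ rational and $\tau=c_1(\cQ_p)^2$. The
polynomial \eqref{eq:trinomial} is $t(2t-1)-q$. Only its root
$(1-\sqrt{1+8q})/4$ contributes, and we shall find
\begin{equation}\label{eq:example}
 Z^{\mathrm e}_\tau=q\,W^{K_S^2},\qquad
 W=\frac{\delta(3+\delta)^2}{8(1+\delta)}=1+4q-7q^2+30q^3-\cdots,\qquad
 \delta=\sqrt{1+8q}.
\end{equation}

\subsection{Strategy of the proof}
The reduction to Jacobians of integral curves, and the use of blowups to obtain
a line bundle of degree one on the curves, go back to \cite[Section~1.3]{JOP}
for $N=1$. From \cite{And} we take the idea of working over an arbitrary base
$B$, of interpolating in a twist, and of specializing by exchanging the order
of two expansions. The steps are as follows.

\smallskip\noindent\textbf{Step 1: localization
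(Sections~\ref{sec:loc} and~\ref{sec:hilb}).}
The equivariant series is a finite sum of integrals of \emph{Hilbert series},
which depend on a surface and on $k$ line bundles on $S\times B$.

\smallskip\noindent\textbf{Step 2: twisting (Section~\ref{sec:twist}).}
Every Hilbert series is a product of integer powers of Hilbert series of
\emph{good} geometries.

\smallskip\noindent\textbf{Step 3: residues
(Sections~\ref{sec:curves} and~\ref{sec:res}).}
For a good geometry, the Abel map is a virtual projective bundle in every
degree. The sum over all degrees is one rational function evaluated at the
roots.

\smallskip\noindent\textbf{Step 4: symmetry and duality
(Section~\ref{sec:proof}).}
Symmetrizing and specializing gives Theorem~\ref{thm:main}. Dualizing the
sheaves on the curves, as in \cite{PT} for stable pairs, gives
Theorem~\ref{thm:middle}.

\smallskip
Theorem~\ref{thm:VW} is proved independently in Section~\ref{sec:VW}.
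Section~\ref{sec:examples} contains the proof of Theorem~\ref{thm:sharp} and
some checks.

\subsection{Notation}
For a scheme $X$, the projection $S\times X\to X$ is $\pi$. For classes $E,F$
on $S\times X$ we put $\langle E,F\rangle=R\pi_*\RHom(E,F)$ and write
$\chi(E,F)$ for its rank. Serre duality reads
$\langle E,F\rangle^\vee=\langle F,E\omega\rangle$. Duals and restrictions of
$K$-classes are derived. The symbol $Ee^x$ denotes $E$ with $x$ added to each
Chern root. Cohomology has rational coefficients.

\section{Quot schemes and descendent series}

The group $\Ext^2(K,Q)$ is dual to $\Hom(Q,K\otimes\omega)$. The latter
vanishes if $r=0$, and it always embeds in
$\Hom(\OO_S^{\oplus N},\omega^{\oplus N})$. So if $r=0$ or $p_g(S)=0$, the
standard obstruction theory of $\Quot_n$ is perfect, with
$T^{\vir}=\langle\K,\cQ\rangle$; see \cite{OP}. Riemann--Roch gives
\eqref{eq:vd}.

\begin{definition}\label{def:desc}
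A \emph{basic insertion} is a class $\pi_*P$, where $P$ is a polynomial in the
classes $\ch_j(\K)$, $c_j(T_S)$ and $\ch_j(\alpha)$, with $\alpha\in K^0(S)$. A
\emph{$K$-theoretic basic insertion} is a class
$\psi^jR\pi_*(\K\otimes\alpha)$, where $\psi^j$, $j\in\Z$, is an Adams
operation; we identify it with its Chern character. In either setting, a
\emph{descendent} is a polynomial over $\Q$ in basic insertions, given by a
formula independent of $n$.
\end{definition}

Put $\alpha^{[n]}=R\pi_*(\cQ\otimes\alpha)$. By Grothendieck--Riemann--Roch
(GRR), the classes $\ch_j(\alpha^{[n]})$ and $c_j(T^{\vir})$ are descendents.
By Newton's identities, the exterior powers of $\alpha^{[n]}$ and their duals
are $K$-theoretic descendents. So the series of \cite{JOP,AJLOP} are included.

By virtual Riemann--Roch \cite{FG}, each of our three series has the form
\[
 Z_\tau=\sum_nq^n\intvir{\Quot_n}\tau\,f(T^{\vir}),\qquad f(x)=x/g(x),
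\]
where $f$ is extended multiplicatively and the data are as follows.
\[
\begin{array}{c|ccc}
 & Z^0 & Z^{\mathrm e} & Z^K\\ \hline
 g(x) & x & x/(1+x) & (1-e^{-x})/(1-ye^{-x})\\
 c & 0 & 2 & 1+y\\
 \kk & \Q & \Q & \Q(y)
\end{array}
\]
We treat the three cases together and write $\RF=\RF_{N,r}(c)$. In the third
case a ``polynomial in $x$'' means a Laurent polynomial in $e^x$, and a
``rational function of $x$'' means a rational function of $e^x$. We shall use
the formula
\begin{equation}\label{eq:twist}
 g(Ee^x)=g(x)^{\rk E}\exp\Bigl(\sum_{a\geq1}(\log g)^{(a)}(x)\,\ch_a(E)\Bigr),
\end{equation}
in which the functions $(\log g)^{(a)}$ are rational.

\section{Root fields, residues, and specialization}\label{sec:fields}

\subsection{The degree of the root field}
Put $s=k-r=N-2r$.

\begin{lemma}\label{lem:degree}
Let $c\neq0$ and $0<r<k$. The roots of \eqref{eq:trinomial} fall into
$d=\gcd(N,r)$ classes of size $k/d$, such that the conjugates of the set of
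roots of $\varphi$ over $\kk(q)$ are exactly the sets with $s/d$ elements in
each class. In particular $[\RF:\kk(q)]$ is given by \eqref{eq:degree}.
\end{lemma}
\begin{proof}
As $\kk$ is algebraically closed in $\kk((q))$, extending scalars does not
change the set of conjugates. After rescaling $t$ and $q$, we have to find the
monodromy group of $t\mapsto t^s(t-1)^r$ over $\C$. Apart from $0$ and $1$, the
only critical point is $s/k$, and it is simple. So the group is generated by a
transposition and by the monodromy $\gamma$ around $q=0$. Here $\gamma$ is the
product of an $s$-cycle $(a_i)_{i\in\Z/s}$ on the roots of $\varphi$ and an
$r$-cycle $(a'_j)_{j\in\Z/r}$ on the other roots. By transitivity we may assume
that the transposition is $(a_0\,a'_0)$.

Its conjugates under the powers of $\gamma$ are the $(a_i\,a'_j)$ with
$i\equiv j$ modulo $d$. They generate the product of the symmetric groups of
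the $d$ residue classes. This subgroup is normal, and $\gamma$ preserves the
set $\{a_i\}$. The orbit of that set is therefore as stated.
\end{proof}

\subsection{The equivariant roots}
Let $\KK=\kk((z))$, and let $w_1,\ldots,w_N$ be distinct integer multiples of
$z$. For a subset $A\subset\{1,\ldots,N\}$ with $k$ elements put
\[
 u_A(x)=\frac{\prod_{j\notin A}g(w_j-x)}{\prod_{j\in A}g(x-w_j)},\qquad
 \rho_A(x)=-\frac{d}{dx}\log u_A(x).
\]
For $i\in A$ the function $u_A$ has a simple pole at $w_i$, so $1/u_A$ is a
local coordinate there. Hence there is a unique series $b_i\in w_i+q\KK[[q]]$
with
\begin{equation}\label{eq:bethe}
 q\,u_A(b_i)=1 .
\end{equation}
For a bijection $\sigma:\{1,\ldots,k\}\to A$ we write
$b_\sigma=(b_{\sigma(1)},\ldots,b_{\sigma(k)})$.

\begin{lemma}\label{lem:hensel}
The coefficients of $\varphi_A(t)=\prod_{i\in A}(t-g(b_i))$ lie in
$\kk[[q,z]]$. Regarded as power series in $z$, they lie in $\RF[[z]]$.
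\end{lemma}
\begin{proof}
Put $t=g(x)$. Direct substitution shows that $g(x-w_j)$ and $g(w_j-x)$ are
quotients of polynomials of degree at most one in $t$ over $\kk[[z]]$, whose
numerators and denominators reduce modulo $z$ to those of $t/1$ and $t/(ct-1)$
respectively. Clearing denominators in
$\prod_{j\in A}g(x-w_j)-q\prod_{j\notin A}g(w_j-x)$ gives a polynomial
$\Phi_A\in\kk[[z]][q,t]$ with
\[
 \Phi_A\equiv t^k(ct-1)^r-qt^r\pmod z .
\]
By Hensel's lemma over $\kk[[q,z]]$, it has a unique monic factor congruent to
$t^k$ modulo $(q,z)$, and this factor is coprime to its cofactor. At $q=0$ the
factor has the distinct roots $g(w_i)$, $i\in A$, so it is $\varphi_A$.

Modulo $z$, it equals $t^r\varphi$ if $r<k$ and $t^k$ if $r\geq k$. In both
cases the reduced factorization is defined over $\RF$. It lifts to $\RF[[z]]$
by Hensel's lemma. This lift is the given factorization, by uniqueness of the
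lift over $\kk((q))[[z]]$.
\end{proof}

\begin{theorem}[Regular specialization]\label{thm:spec}
Let $F\in\kk[[q,z]][q^{-1}]$ belong to the subfield of $\KK((q))$ generated
over $\KK(q)$ by the coefficients of all the $\varphi_A$. Then
$F|_{z=0}\in\RF$.
\end{theorem}
\begin{proof}
Write $E_2F=E_1$, where $E_1$ and $E_2\neq0$ are polynomials over $\kk[[z]]$ in
$q$ and these coefficients. By Lemma~\ref{lem:hensel} this is an identity in
$\kk[[q,z]][q^{-1}]$, which is also a subring of $\kk((q))((z))$. There
$E_1,E_2\in\RF[[z]]$, so $F\in\RF((z))$.
\end{proof}

\subsection{Residue series}
Let $\RR_A$ be the ring of polynomials in $x_1,\ldots,x_k$ over $\KK$,
localized at the numerators and denominators of the functions
\[
 g\bigl(\pm(x_i-w_j)\bigr),\qquad g(x_i-x_l)\quad(i\neq l),\qquad\rho_A(x_i).
\]
It is stable under partial derivatives and under permutations of the $x_i$.
None of the inverted elements vanishes at $b_\sigma$, so evaluation at
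$b_\sigma$ is a homomorphism $\RR_A\to\KK((q))$.

Put $\nabla_iF=\partial_{x_i}(F/\rho_A(x_i))$. For a polynomial
$\Omega=\sum_{\boldsymbol e}\Omega_{\boldsymbol e}\,\mmu^{\boldsymbol e}$ in
$\mmu=(\mu_1,\ldots,\mu_k)$ over $\RR_A$, define
\[
 \mathsf S(\Omega)=\prod_{i=1}^k\frac{-1}{\rho_A(x_i)}\cdot
 \sum_{\boldsymbol e}\nabla^{\boldsymbol e}\Omega_{\boldsymbol e}\ \in\RR_A .
\]

\begin{proposition}\label{prop:sum}
Substitute $x_i=w_{\sigma(i)}-h_i$, and suppose that near $h=0$ the
$\Omega_{\boldsymbol e}$ have poles only along the hyperplanes $h_i=0$. Then
\[
 \sum_{\mmu\in\Z^k}q^{|\mmu|}\Res_{h=0}\Bigl(\Omega(\mmu,x)
 \prod_iu_A(x_i)^{\mu_i}\Bigr)=\mathsf S(\Omega)(b_\sigma),
\]
where $|\mmu|=\sum\mu_i$ and $\Res_{h=0}$ is the coefficient of
$(h_1\cdots h_k)^{-1}$.
\end{proposition}
\begin{proof}
Since $(u_A^\mu)'=-\mu\rho_Au_A^\mu$, integration by parts replaces each factor
$\mu_i$ by $\nabla_i$. So we may assume that $\Omega$ does not depend on
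$\mmu$. In the coordinates $t_i=1/u_A(x_i)$ we have
$dh_i=-dt_i/(t_i\rho_A(x_i))$. The residue is therefore the coefficient of
$\prod t_i^{\mu_i}$ in $\mathsf S(\Omega)$. This Laurent series has exponents
bounded below, and the sum sets every $t_i$ equal to $q$.
\end{proof}

\section{Localization}\label{sec:loc}

Let $\C^*$ act on $\OO_S^{\oplus N}$ with character $V=\sum_je^{w_j}$, and put
$V_A=\sum_{j\in A}e^{w_j}$. We lift $\tau$ by using the equivariant class $\K$;
in cohomology we also allow the polynomials $P$ to depend on $z$. Then
\[
 J_n(z)=\intvir{\Quot_n}\tau\,f(T^{\vir})\ \in\kk[[z]]
\]
is defined degree by degree, and $J_n(0)$ is the coefficient of $q^n$ in
$Z_\tau$.

\begin{proposition}[Fixed loci]\label{prop:fixed}
For each $A$ choose a bijection $\sigma:\{1,\ldots,k\}\to A$. The fixed locus
of $\Quot_n$ is the disjoint union of the schemes
$\prod_{i=1}^k(S^{[m_i]}\times\Hilb_{\beta_i}(S))$, over all $A$, all effective
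decompositions $\beta=\sum\beta_i$, and all $m_i\geq0$ with
\begin{equation}\label{eq:n}
 n=r\chi(\OO_S)+\sum_i\bigl(m_i-\tfrac12\beta_i(\beta_i+K_S)\bigr).
\end{equation}
Let $I_i$ be the ideal of the $i$th universal subscheme, $L_i$ the line bundle
of the $i$th universal divisor, and $M_i=\omega L_i^{-1}$. Then
\begin{equation}\label{eq:kernel}
 \K=\sum_iI_iL_i^{-1}e^{w_{\sigma(i)}},
\end{equation}
and the virtual class of the fixed locus is
$\prod_ie\bigl((M_i^{[m_i]})^\vee\bigr)\cap
\prod_i\bigl([S^{[m_i]}]\times[\Hilb_{\beta_i}(S)]^{\vir}\bigr)$.
\end{proposition}
\begin{proof}
A fixed kernel is a direct sum of ideals, exactly $k$ of which are nonzero; $A$
records which. The fixed part of $\langle\K,V-\K\rangle$ is
$\sum_i\langle I_iL_i^{-1},\OO-I_iL_i^{-1}\rangle$. So the fixed locus, with
its virtual tangent class, is a product of $k$ Quot schemes of torsion
quotients of $\OO_S$. These data determine the virtual class
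\cite[Theorem~4.6]{Sie}. For one factor the assertion is
\cite[Lemma~1, Propositions~1 and~2]{Lim}, based on \cite{GT}.
\end{proof}

There are finitely many effective decompositions of $\beta$. A nonempty
projective $\C^*$-scheme has a fixed point, so $\Quot_n$ is empty for $n\ll0$.

\section{The Hilbert series and universality relative to a base}\label{sec:hilb}

By linearity we may assume that $\tau=D_1\cdots D_\ell$ is a product of basic
insertions. Let $B$ be a smooth connected projective variety. A
\emph{geometry over $B$} is a datum $\GG$ consisting of a smooth projective
surface $S$, line bundles $L_1,\ldots,L_k$ on $S\times B$, and the classes
$\alpha\in K^0(S)$ that occur in the formulas for the $D_a$. We impose no
condition on $p_g(S)$. We write $\beta_i$ for the class of $L_i$ on a fiber,
$\beta=\sum\beta_i$ and $M_i=\omega L_i^{-1}$. Intersection numbers of the
$M_i$ are taken on a fiber.

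On $\prod_iS^{[m_i]}\times B$ define $\K$ by \eqref{eq:kernel}, and split
$T=\langle\K,V-\K\rangle$ into its fixed and moving parts. Put
\[
 \HB=H^{\mathrm{even}}(B)[\epsilon_1,\ldots,\epsilon_\ell]/
 (\epsilon_1^2,\ldots,\epsilon_\ell^2),\qquad
 \Theta=\prod_a(1+\epsilon_aD_a).
\]
We denote all projections to $B$ by $p$. The \emph{scalar part} of an element
over $\HB$ is its image under $\HB\to\Q$. An element is invertible when its
scalar part is, because the kernel is nilpotent.

\begin{definition}
The \emph{Hilbert series} of $\GG$ is the element of $\HB\otimes\KK((q))$ given
by
\[
 \YY_\sigma(\GG)=\sum_{\mm\in\Z_{\geq0}^k}q^{n}\,p_*\Bigl(
 \prod_ie\bigl((M_i^{[m_i]})^\vee\bigr)\,
 \frac{f(T^{\mathrm{fix}})}{g(T^{\mathrm{mov}})}\,\Theta\Bigr),
\]
with $n$ as in \eqref{eq:n}.
\end{definition}

The term $\mm=0$ has nonzero scalar part, so $\YY_\sigma(\GG)$ is invertible.

\begin{proposition}\label{prop:to-hilbert}
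There are finitely many geometries $\GG_\lambda$ over bases $B_\lambda$, all
with the given $S$ and $\beta$, and numbers $a_\lambda\in\Q$, independent of
$A$, of $\sigma$ and of the weights, such that
\[
 \sum_nq^nJ_n(z)=\sum_AZ_A,\qquad
 Z_A=\sum_\lambda a_\lambda\int_{B_\lambda}
 [\epsilon_1\cdots\epsilon_\ell]\,\YY_\sigma(\GG_\lambda).
\]
The second formula holds for every bijection $\sigma$ onto $A$.
\end{proposition}
\begin{proof}
Let $Z_A$ be the sum of the contributions to the virtual localization formula
\cite{GP} of all fixed loci with the given $A$. Any $\sigma$ may be used to
enumerate them. For each effective decomposition of $\beta$, write
$\prod_i[\Hilb_{\beta_i}(S)]^{\vir}$ as a combination of classes of
subvarieties. Take their resolutions as the $B_\lambda$ and apply the
projection formula.
\end{proof}

Let $\kappa(\GG)$ be the family of classes $\pi_*P\in H^*(B)$, indexed by the
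monomials $P$ in $c_1(L_i)$, $c_j(T_S)$ and $\ch_j(\alpha)$. We use the theorem
of Ellingsrud, G\"ottsche and Lehn \cite{EGL} in the following relative form,
proved in \cite[Section~5.3]{And}.

\begin{quote}
Consider on $\prod_iS^{[m_i]}\times B$ a product of classes $\pi_*P'$, where
each $P'$ is a monomial in $\ch_j(I_i)$, $c_1(L_i)$, $c_j(T_S)$ and
$\ch_j(\alpha)$. Its pushforward to $B$ is a polynomial in $\kappa(\GG)$ that
depends only on $\mm$ and on the monomials. The surface may be disconnected.
\end{quote}

\begin{proposition}[Multiplicativity]\label{prop:mult}
If $\kappa(\GG)=\sum_jn_j\kappa(\GG_j)$ for integers $n_j$ and geometries over
the same $B$, then $\YY_\sigma(\GG)=\prod_j\YY_\sigma(\GG_j)^{n_j}$.
\end{proposition}
\begin{proof}
The exponent $n$ and the ranks of the weight spaces of $T$ are determined by
$\mm$ and $\kappa(\GG)$. By \eqref{eq:twist}, GRR and the statement just
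quoted, $\YY_\sigma(\GG)$ therefore depends only on $\kappa(\GG)$.

Under disjoint union of surfaces, $\kappa$ is additive. The Hilbert schemes
decompose into products, on which $T$, $M_i^{[m_i]}$, $D_a$ and $n$ are sums.
So $\YY_\sigma$ is multiplicative. Now move the terms with $n_j<0$ to the other
side and compare the two disjoint unions.
\end{proof}

From now on all surfaces are connected.

\section{Twisting and blowing up}\label{sec:twist}

\begin{definition}
A geometry is \emph{good} if, for each $i$,
\begin{enumerate}[label=(\alph*),leftmargin=2.2em]
\item $M_i$ has a section whose zero scheme $\cC_i\subset S\times B$ is a flat
family of integral curves over $B$, smooth if $B$ is a point;
\item some line bundle $H_i$ on $S$ has degree one on these curves.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:good}
For every geometry $\GG$ over $B$, the family $\kappa(\GG)$ is an integral
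linear combination of the $\kappa(\GG_j)$ for finitely many good geometries
$\GG_j$ over $B$.
\end{proposition}
\begin{proof}
\emph{Blowing up.} Let $\GG^{(l)}$ be obtained by blowing up $l$ distinct
points of $S$ and pulling back the $L_i$ and the $\alpha$. The classes $1$,
$c_1$, $c_1^2$, $c_2$ of the blowup push forward to $1$, $c_1$,
$c_1^2-l[\mathrm{pt}]$, $c_2+l[\mathrm{pt}]$. So $\kappa(\GG^{(l)})$ is an
affine function of $l$, and
\[
 \kappa(\GG)=(l+1)\kappa(\GG^{(l)})-l\,\kappa(\GG^{(l+1)}).
\]
Put $\delta=\dim B$. We may thus assume that $S$ is such a blowup, with
exceptional curves including $E_0,\ldots,E_{\delta+3}$. Then $M_i\cdot E_j=-1$
for all $i,j$.

\emph{Twisting.} Choose a very ample line bundle $\mathcal H$ on $S\times B$
with the same degree on all the $E_j$. For an integer $a$ and
$I\subset\{1,\ldots,\delta+3\}$, put
$P_I=\bigotimes_{j\in I}\mathcal H^a(-E_j)$. Let $\GG_I$ be obtained by
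replacing every $L_i$ by $L_iP_I^{-1}$. Since $\dim(S\times B)=\delta+2$, the
classes $\kappa$ are polynomials of degree at most $\delta+2$ in the first
Chern class of the twist. Their differences of order $\delta+3$ vanish:
\[
 \sum_I(-1)^{|I|}\kappa(\GG_I)=0 .
\]
It remains to see that $\GG_I$ is good for $I\neq\varnothing$ and $a\gg0$. For
$j\in I$ we have $(M_iP_I)\cdot(E_j-E_0)=1$, which gives (b).

\emph{Integral fibers.} For (a) we follow \cite[Section~7.2]{And}. For $a\gg0$,
Serre vanishing shows that $M_iP_I$ is $(2\delta+1)$-very ample on every fiber
$S\times\{b\}$, and that its global sections surject onto its sections on every
fiber. A general $\delta$-dimensional linear subsystem of a $(2\delta+1)$-very
ample system contains only integral curves \cite[Proposition~5.1]{KT}. So for
each $b$ the global sections that fail to define an integral curve over $b$
have codimension greater than $\dim B$. A general section therefore defines an
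integral curve over every $b$. Its zero scheme is a relative Cartier divisor,
hence flat. If $B$ is a point, it is smooth by Bertini's theorem.
\end{proof}

\section{Families of integral curves}\label{sec:curves}

Fix a good geometry, and put
\[
 v_i=\tfrac12M_i(M_i-K_S)=\tfrac12\beta_i(\beta_i-K_S),\qquad
 \mu_i=m_i-v_i,\qquad n_0=r\chi(\OO_S)-K_S\cdot\beta .
\]
Then \eqref{eq:n} reads $n=n_0+|\mmu|$. The curves of $\cC_i$ have arithmetic
genus $\gamma_i=1+\frac12M_i(M_i+K_S)$.

Let $\overline J_i\to B$ be the compactified Jacobian of rank one torsion-free
sheaves $F$ on these curves with $\chi(F\omega)=0$. It is projective \cite{AK}.
Both $\overline J_i$ and the relative Hilbert scheme $\cC_i^{[m]}$ are flat
over $B$, and their fibers are integral local complete intersections of
dimensions $\gamma_i$ and $m$ respectively \cite{AIK}.

Since $\chi(F\omega H_i)=1$, there is a universal sheaf $\cA_i$ on
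$S\times\overline J_i$ \cite[Theorem~4.6.5]{HL}. Then
$\cA_i(\mu)=\cA_iH_i^{-\mu}$ is universal for the sheaves with
$\chi(F\omega)=-\mu$. Put
\[
 E_i=-\langle\cA_i(\mu_i),\omega^{-1}\rangle,\qquad
 \rk E_i=\mu_i-K_S\cdot M_i=m_i+1-\gamma_i .
\]
Let $\overline J$ and $\cC^{[\mm]}$ be the fiber products over $B$ of the
$\overline J_i$ and of the $\cC_i^{[m_i]}$. We set $\cC^{[\mm]}=\varnothing$ if
some $m_i<0$.

\begin{lemma}[The Abel map in all degrees]\label{lem:abel}
For every $\mm\in\Z^k$ there are a morphism
$\mathrm{ab}:\cC^{[\mm]}\to\overline J$ over $B$ and line bundles $e^{h_i}$ on
$\cC^{[\mm]}$ such that
\begin{equation}\label{eq:ideal}
 I_iL_i^{-1}=\omega^{-1}+\cA_i(\mu_i)e^{-h_i}
 \qquad\text{in }K^0(S\times\cC^{[\mm]}).
\end{equation}
For every power series $\Xi(h)$ over $H^*(\overline J)$,
\begin{equation}\label{eq:push}
 \mathrm{ab}_*\bigl(\Xi(h)\cap[\cC^{[\mm]}]\bigr)
 =\Res_{h=0}\frac{\Xi(h)}{\prod_ie(E_ie^{h_i})}\cap[\overline J].
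\end{equation}
The same holds with any other universal families in place of the
$\cA_i(\mu_i)$.
\end{lemma}
\begin{proof}
We first treat one factor and drop the index. The complex
$R\pi_*\RHom(\cA(\mu),\omega^{-1})[1]$ has amplitude $[0,1]$. Represent it by
vector bundles $E^0\to E^1$. Since $\OO(\cC)=\omega L^{-1}$, there is an exact
sequence
\begin{equation}\label{eq:curve-seq}
 0\to\omega^{-1}\to L^{-1}\to L^{-1}|_{\cC}\to0 .
\end{equation}
Let $Y$ be a $\overline J$-scheme and $\xi$ a line bundle on $Y$, and put
$F=\cA(\mu)_Y\otimes\xi$. The equation of $\cC$ annihilates $F$. Hence
$\Hom(F,L^{-1})=0$, and the map $\Ext^1(F,\omega^{-1})\to\Ext^1(F,L^{-1})$ is
zero. We obtain
\[
 \Hom(F,L^{-1}|_{\cC_Y})=\Ext^1(F,\omega^{-1})
 =\ker\bigl(\Hom(\xi,E^0_Y)\to\Hom(\xi,E^1_Y)\bigr).
\]

The curves are integral. So a map $F\to L^{-1}|_{\cC_Y}$ that is nonzero on
every fiber is injective on every fiber, and its cokernel is flat of length
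$v+\mu=m$. It identifies $F$ with $I_{Z/\cC}L^{-1}$ for a family $Z$ of
subschemes of length $m$. Conversely, every such $Z$ arises in this way, by the
universal property of $\overline J$. Thus $\cC^{[m]}$ is the zero scheme of
$\OO(-1)\to E^0\to E^1$ in the bundle of lines $\PP(E^0)$. This includes the
case $m<0$, where the zero scheme is empty. With $h=c_1(\OO(1))$, the sequence
\eqref{eq:curve-seq} gives \eqref{eq:ideal}.

For all factors together, $\cC^{[\mm]}$ is the zero scheme of a section of
$\bigoplus_iE_i^1e^{h_i}$ on the fiber product of the $\PP(E_i^0)$, which is
Cohen--Macaulay. It is empty or of dimension
$\dim B+|\mm|=\dim\overline J+\sum_i(\rk E_i-1)$. So the section is regular and
its zero scheme has class $\prod_ie(E_i^1e^{h_i})$. Pushforward from
$\PP(E_i^0)$ is division by $e(E_i^0e^{h_i})$ followed by the residue, which
gives \eqref{eq:push}.
\end{proof}

\section{The Hilbert series as a residue}\label{sec:res}

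\subsection{The integrand}
We keep a good geometry. With indeterminates $x_1,\ldots,x_k$, put
\begin{equation}\label{eq:K-on-J}
 \cA=\sum_i\cA_i(\mu_i)e^{x_i},\qquad\K=\omega^{-1}V_A+\cA .
\end{equation}
By \eqref{eq:ideal}, this is the restriction of \eqref{eq:kernel} to
$\cC^{[\mm]}$ when $x_i=w_{\sigma(i)}-h_i$. The point is that
\eqref{eq:K-on-J} involves $A$ but not $\sigma$. We have $T=T_0+T_1+T_2+T_3$,
where
\begin{align*}
 T_0&=\chi(\OO_S)\,V_A^\vee V_{A^c},&
 T_1&=\langle\cA,V-\omega^{-1}V_A\rangle-\langle\omega^{-1}V_A,\cA\rangle,\\
 T_2&=-\sum_{i\neq l}\langle\cA_i(\mu_i),\cA_l(\mu_l)\rangle e^{x_l-x_i},&
 T_3&=-\sum_i\langle\cA_i,\cA_i\rangle .
\end{align*}
Define $\Omega_A$ by
\begin{equation}\label{eq:Omega}
 \Omega_A(\mmu,x)\prod_iu_A(x_i)^{\mu_i}
 =(-1)^{\sum v_i}\,p_*\Bigl(\frac{f(T_3)\,\Theta}{g(T_0+T_1+T_2)}
 \cap[\overline J]\Bigr).
\end{equation}

\begin{proposition}[Residue form]\label{prop:residue-form}
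The function $\Omega_A$ is a polynomial in $\mmu$ over $\HB\otimes\RR_A$, and
for every bijection $\sigma$ onto $A$,
\[
 \YY_\sigma(\GG)=q^{n_0}\,\mathsf S(\Omega_A)(b_\sigma).
\]
\end{proposition}
\begin{proof}
\emph{Step 1: dependence on $\mmu$.} Put $G_i=\langle\cA_i(\mu_i),\OO\rangle$,
of rank $-\mu_i$. By Serre duality,
\begin{equation}\label{eq:T1}
 T_1=\sum_i\Bigl(\sum_{j\notin A}G_ie^{w_j-x_i}
 +\sum_{j\in A}(G_i+E_i)e^{w_j-x_i}-\sum_{j\in A}G_i^\vee e^{x_i-w_j}\Bigr).
\end{equation}
The rank of $G_i+E_i$ is $-K_S\cdot M_i$, and the coefficient of $e^{x_l-x_i}$
in $T_2$ has rank $M_i\cdot M_l$. So when \eqref{eq:Omega} is expanded by
\eqref{eq:twist}, the factors with exponents depending on $\mmu$ multiply to
$\prod u_A(x_i)^{\mu_i}$.

The pushforward may be computed on a resolution of $\overline J$. There all
Chern characters are polynomials in $\mmu$, by GRR, and $\Theta$ is a
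polynomial in $\mmu$ and $x$. Classes of positive degree are nilpotent. This
proves the first assertion, and shows that $\Omega_A$ satisfies the hypothesis
of Proposition~\ref{prop:sum}.

\emph{Step 2: the Euler classes.} The section of $M_i$ induces a section of
$M_i^{[m_i]}$. The common zero scheme of these sections is $\cC^{[\mm]}$, which
has the expected dimension. So the product of Euler classes in $\YY_\sigma$ is
$(-1)^{|\mm|}[\cC^{[\mm]}]$.

\emph{Step 3: the fixed part.} For $x_i=w_{\sigma(i)}-h_i$ we have
$T^{\mathrm{fix}}=T_3+T_1^{\mathrm{fix}}$, where
\[
 T_1^{\mathrm{fix}}=\sum_i\bigl(E_ie^{h_i}+G_ie^{h_i}-(G_ie^{h_i})^\vee\bigr).
\]
Since $f(x)=x/g(x)$, we get an identity of Laurent series in $h$:
\[
 f(T_1^{\mathrm{fix}})=(-1)^{|\mmu|}\,
 \frac{\prod_ie(E_ie^{h_i})}{g(T_1^{\mathrm{fix}})} .
\]
The numerator cancels the denominator in \eqref{eq:push}, and
$(-1)^{|\mm|+|\mmu|}=(-1)^{\sum v_i}$. Hence the $\mm$th term of $\YY_\sigma$
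is $q^{n_0+|\mmu|}$ times the residue of \eqref{eq:Omega}. The same computation
shows that this residue vanishes when some $m_i<0$. We may therefore sum over
all $\mmu\in\Z^k$ and apply Proposition~\ref{prop:sum}.
\end{proof}

\subsection{A closed formula over a point}
For any geometry define a unit of $\RR_A$ by
\begin{multline*}
 U_A=(-1)^{\sum v_i}\prod_{i\in A,\ j\notin A}g(w_j-w_i)^{-\chi(\OO_S)}
 \prod_{i\neq l}g(x_l-x_i)^{-M_i\cdot M_l}\\
 \times\prod_{i=1}^k\Bigl(f(0)^{M_i^2}\,
 \bigl(-\rho_A(x_i)\bigr)^{M_i(M_i+K_S)/2}
 \prod_{j\in A}g(w_j-x_i)^{K_S\cdot M_i}\Bigr).
\end{multline*}
The next statement is a formula of Vafa--Intriligator type. For $r=0$ such
formulas appear in \cite{OP,Lim,AJLOP,And}.

\begin{proposition}\label{prop:closed}
For every geometry over a point, without insertions,
$\YY_\sigma(\GG)=q^{n_0}U_A(b_\sigma)$. Let $\eta$ be an algebraic class of
positive degree on $S$. An insertion $\pi_*(\eta\ch_{j+1}(\K))$ multiplies this
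series by $1+\epsilon D(b_\sigma)$, where
\[
 D(x)=\begin{cases}
 \frac1{j!}\bigl(\sum_i(\eta\cdot M_i)x_i^j
   -(\eta\cdot K_S)\sum_{i\in A}w_i^j\bigr)&\text{if }\eta\in H^2(S),\\[2pt]
 \frac1{(j+1)!}\bigl(\int_S\eta\bigr)\sum_{i\in A}w_i^{j+1}
   &\text{if }\eta\in H^4(S).\end{cases}
\]
\end{proposition}
\begin{proof}
The number $n_0$, the exponents in $U_A$ and the functions $D$ are linear in
$\kappa(\GG)$. By Propositions~\ref{prop:mult} and~\ref{prop:good} we may
assume that $\GG$ is good. Then $\overline J_i$ is a Jacobian, with theta class
$\theta_i$, and we take for $\cA_i$ a Poincar\'e bundle normalized at a point
of the curve.

The class $\ch\cA_i(\mu_i)$ equals $[\cC_i]$ modulo
$H^{\geq3}(S)\otimes H^*(\overline J_i)$. So the coefficients of $T_2$ and
$T_3$ have no Chern character in positive degree, and the insertions equal
$D(x)$. Moreover $\ch G_i=\rk G_i+\theta_i$ and $\ch E_i=\rk E_i-\theta_i$
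\cite[Chapter~VIII]{ACGH}. By \eqref{eq:twist} and \eqref{eq:T1},
\[
 \frac1{g(T_1)}=\prod_i\Bigl(u_A(x_i)^{\mu_i}\,e^{-\rho_A(x_i)\theta_i}
 \prod_{j\in A}g(w_j-x_i)^{K_S\cdot M_i}\Bigr).
\]
The integral of $e^{-\rho\theta_i}$ over $\overline J_i$ is
$(-\rho)^{\gamma_i}$. Hence $\Omega_A$ does not depend on $\mmu$, and dividing
it by $\prod_i(-\rho_A(x_i))$ gives $U_A\Theta$.
\end{proof}

\section{Proofs of algebraicity and of the functional equation}\label{sec:proof}

\begin{theorem}\label{thm:hilbert}
For every geometry $\GG$ over $B$ and every $A$ there is an element
$R_A\in\HB\otimes\RR_A$ such that $\YY_\sigma(\GG)=q^{n_0}R_A(b_\sigma)$ for
all bijections $\sigma$ onto $A$.
\end{theorem}
\begin{proof}
If $\GG$ is good, take $R_A=\mathsf S(\Omega_A)$. The scalar part of
$\YY_\sigma(\GG)$ is computed by restriction to a point of $B$, so it is
$q^{n_0}U_A(b_\sigma)$. We may therefore replace the scalar part of $R_A$ by
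$U_A$, which makes $R_A$ invertible. The general case follows by taking
products of integer powers, using Propositions~\ref{prop:mult}
and~\ref{prop:good}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:to-hilbert} and Theorem~\ref{thm:hilbert}, there is an
$R\in\RR_A$ with
\begin{equation}\label{eq:ZA}
 Z_A=q^{n_0}R(b_\sigma)\qquad\text{for every }\sigma .
\end{equation}
Averaging over $\sigma$, we may take $R$ symmetric. It is then a quotient of
symmetric polynomials in the $g(x_i)$ whose denominator does not vanish at
$b_\sigma$. So $Z_A$ lies in the field generated over $\KK(q)$ by the
coefficients of $\varphi_A$. Theorem~\ref{thm:spec}, applied to
$\sum_nq^nJ_n(z)=\sum_AZ_A$, gives $Z_\tau\in\RF$.

For $r=0$ we have $\varphi=t^N-q$, so $\RF=\kk(q)$. For $0<2r<N$ the degree of
$\RF$ is given by Lemma~\ref{lem:degree}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:middle}]
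Here $k=r$ and $g(x)=x$, and the preceding proof shows that $Z^0_\tau$ is
rational. We may assume that $\tau$ is a product of homogeneous basic
insertions, of total degree \eqref{eq:vd}. For any homogeneous lift, $J_n(z)$
is then constant, so $Z^0_\tau=\sum_AZ_A$ for every choice of weights. Put
$P_A(x)=\prod_{j\in A}(x-w_j)$. The $b_i$ are now all the roots of
\[
 \Phi_A=P_A-(-1)^rq\,P_{A^c},
\]
and so $Z_A\in\KK(q)$.

\emph{Step 1: the poles.} Let $q_0\neq0,(-1)^r$ be an algebraic number. At
$q=q_0$ the polynomial $\Phi_A$ has degree $r$. Its discriminant is a nonzero
polynomial in the weights, as one sees by taking $P_A=P_{A^c}$. Choose distinct
weights for which all these discriminants are nonzero. Then at $q=q_0$ the
roots of $\Phi_A$ are finite, distinct and different from the $w_j$, and
$\rho_A(b_i)=\Phi_A'(b_i)/P_A(b_i)\neq0$. By the definition of $\RR_A$ and
\eqref{eq:ZA}, every $Z_A$ is regular at $q_0$.

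\emph{Step 2: reduction to good geometries.} We compute $Z^0_{\tau^*}$ with the
weights $\tilde w_j=-w_j$, and mark the corresponding objects with a tilde.
Thus $\tilde V=V^\vee$. We lift \eqref{eq:star} to the substitution
$\tilde\K\omega\mapsto(\tilde V-\tilde\K\omega)^\vee$. For $\tilde A=A^c$ we
have
\begin{equation}\label{eq:dual-u}
 \tilde u_{\tilde A}(-x)=1/u_A(x),\qquad\tilde\rho_{\tilde A}(-x)=\rho_A(x).
\end{equation}
So $q\mapsto q^{-1}$ extends to a $\KK$-isomorphism $\iota$ from the splitting
field of $\tilde\Phi_{\tilde A}$ to that of $\Phi_A$. We can choose $\sigma$
and $\tilde\sigma$ with $\iota(\tilde b_{\tilde\sigma})=-b_\sigma$. By
Proposition~\ref{prop:to-hilbert} it suffices to prove
\begin{equation}\label{eq:dual-Y}
 \iota\bigl(\tilde\YY_{\tilde\sigma}(\GG)\bigr)=q^{-\nu}\,\YY_\sigma(\GG)
\end{equation}
for every geometry. Since $\nu$ is linear in $\kappa(\GG)$, we may assume that
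$\GG$ is good.

\emph{Step 3: dualizing the sheaves.} The functor
$F\mapsto\mathcal Ext^1_S(F,\omega^{-2})$ is an involution on flat families of
rank one torsion-free sheaves on the curves; see \cite[Section~7.3]{And}. In
$K$-theory it sends $F$ to $-F^\vee\omega^{-2}$. It takes $\cA_i(\mu_i)$ to a
universal family of sheaves with $\chi(F\omega)=\mu_i-K_S\cdot M_i$. We use
these families to compute $\tilde\YY_{\tilde\sigma}$, as
Lemma~\ref{lem:abel} permits. The term indexed by $\mmu$ then carries the
exponent
\begin{equation}\label{eq:dual-n}
 n_0+\sum_iK_S\cdot M_i-|\mmu|=\nu-n_0-|\mmu| .
\end{equation}

Put $\tilde x=-x$. Then $\tilde\cA=-\cA^\vee\omega^{-2}$ and
$\tilde\K\omega=(V-\K\omega)^\vee$. Consequently $\tilde\Theta=\Theta$,
$\tilde T_0=T_0$ and $\tilde T_2=T_2$, while $f=1$. To compare the remaining
factors, put $G=\langle\cA,V_{A^c}-\omega^{-1}V_A\rangle$. By Serre duality,
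\[
 T_1=G+\langle\cA,V_A\rangle-\langle\cA,V_A\rangle^\vee,\qquad
 \tilde G=G^\vee,\qquad\chi(\tilde\cA,\OO)=-\chi(\cA,\omega^{-1}).
\]
Since $\rk G=r\chi(\cA,\OO)-r\chi(\cA,\omega^{-1})$, it follows that
\[
 e(\tilde T_1)=(-1)^{r\chi(\cA,\omega^{-1})+\rk G}\,e(G)
 =(-1)^{r\chi(\cA,\OO)}e(G)=e(T_1).
\]

So the right-hand sides of \eqref{eq:Omega} for the two computations are equal.
Index the dual sum by $\tilde\mmu=-\mmu$. By \eqref{eq:dual-u} its polynomial
is $\tilde\Omega(\tilde\mmu,\tilde x)=\Omega_A(-\tilde\mmu,-\tilde x)$, and
$\tilde\nabla_i=-\nabla_i$. Hence
$\tilde{\mathsf S}(\tilde\Omega)(\tilde x)=\mathsf S(\Omega_A)(-\tilde x)$.
With \eqref{eq:dual-n} this gives
$\tilde\YY_{\tilde\sigma}=q^{\nu-n_0}\,\mathsf S(\Omega_A)(-\tilde
b_{\tilde\sigma})$, and applying $\iota$ proves \eqref{eq:dual-Y}.
\end{proof}

\begin{remark}[Limits of the method]
For $\dim B>0$ the function $R_A$ is expressed through integrals over
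compactified Jacobians, which we do not evaluate. So we obtain closed formulas
only when the divisor Hilbert schemes contribute through points. For $p_g>0$
and $r>0$, Theorem~\ref{thm:hilbert} still holds, but the obstruction theory of
$\Quot_n$ is in general not perfect.
\end{remark}

\section{Moduli of stable sheaves}\label{sec:VW}

We prove Theorem~\ref{thm:VW}. As in \cite{Mar}, the Quot scheme is compared
with a projective bundle over $\mathsf M$, and the integrand is concentrated on
an open set common to both. On a surface this bundle is only virtual and $\K_p$
is not locally free, so we work with cohomology with supports.

In this section $H=c_1(\OO_S(1))$, and $\mu$ denotes the slope with respect to
$H$. For $F\in\mathsf M$ put $\chi_d=\chi(F(-d),\OO_S)$ and
$\mu_d=dH^2-\mu(F)$.

\begin{lemma}\label{lem:sections}
For $d\gg0$, every slope semistable bundle $G$ of rank $0<k'<k$ with
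$0\leq\mu(G)<\mu_d$ satisfies $h^0(G)/k'<\chi_d/k$.
\end{lemma}
\begin{proof}
Below, $O(1)$ is bounded independently of $G$ and $d$. Let $C\in|H|$ be
general; its genus $\gamma$ satisfies $2\gamma-2=H^2+K_S\cdot H$. By the
Grauert--M\"ulich theorem \cite[Theorem~3.1.2]{HL}, the Harder--Narasimhan
slopes of $G|_C$ are $\mu(G)+O(1)$. Hence $h^0(G(-j)|_C)/k'$ equals
$\mu(G)-jH^2+1-\gamma$ when $\mu(G)-jH^2$ exceeds a fixed constant. It vanishes
when $\mu(G)-jH^2$ is below another constant, and it is bounded in between.
Summing over $j\geq0$ gives
\[
 h^0(G)/k'\leq\psi(\mu(G))+O(1),\qquad
 \psi(\mu)=\frac{\mu^2-(K_S\cdot H)\mu}{2H^2}.
\]
By Riemann--Roch, $\chi_d/k=\psi(\mu_d)+O(1)$. Finally
$\mu(G)\leq\mu_d-1/k^2$, so for large $d$ we have
$\psi(\mu(G))\leq\psi(\mu_d)-d/k^2+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:VW}]
Fix $d$ as in the lemma, such that also $\chi_d>0$ and
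$\Ext^2(F(-d),\OO_S)=0$ for all $F\in\mathsf M$.

\emph{Step 1: two open substacks.} Let $\mathfrak X$ be the stack of pairs
$(K,\phi)$, where $K$ is torsion-free with the rank and Chern classes of
$F(-d)$, and $\phi:K\to\OO_S^{\oplus N}$. The locus where $\phi$ is injective
is $\Quot$. Let $\mathsf P$ be the locus where $K$ is slope stable and
$\phi\neq0$. Both are open in $\mathfrak X$. Put
$\mathcal U=\Quot\cap\mathsf P$.

Represent $R\pi_*\RHom(\cF(-d),\OO^{\oplus N})$ by vector bundles $E^0\to E^1$
on $\mathsf M$. Then $\mathsf P$ is the zero scheme in $\PP(E^0)$ of the
tautological section of $E^1(1)$, and $\K=\cF(-d)\otimes\OO(-1)$ on it. So
$\mathsf P$ is projective. Its virtual class pushes forward to the cap product
of $e(E^1(1))$ with the pullback of $[\mathsf M]^{\vir}$.

The stack $\mathfrak X$ has a natural derived structure, with tangent complex
$R\Hom(K,\operatorname{Cone}\phi)$. It is quasi-smooth along $\Quot$ and along
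$\mathsf P$, and induces their virtual classes. Hence these classes agree on
$\mathcal U$.

Modulo classes of positive degree on $\mathsf M$ we have
$c_k(\K_p^\vee)=h^k$ and $c_1(\K_p^\vee)=kh$, where $h=c_1(\OO(1))$. The class
$\tau$ is pulled back from $\mathsf M$ and has top degree there, and
$ka+b=\rk E^0-\rk E^1-1$. Therefore
\begin{equation}\label{eq:on-P}
 \intvir{\mathsf P}\tau\,c_k(\K_p^\vee)^ac_1(\K_p^\vee)^b
 =k^b\intvir{\mathsf M}\tau .
\end{equation}

\emph{Step 2: supports.} Choose distinct points $p_1,\ldots,p_a\in S$ and
linear forms $\lambda_1,\ldots,\lambda_a$ on $\C^N$. Let
$\mathcal Z_j\subset\mathfrak X$ be the closed locus where either $K$ is not
locally free at $p_j$, or $\lambda_j\circ\phi$ vanishes at $p_j$. On its
complement, $\K_{p_j}^\vee$ is a vector bundle of rank $k$ with a nowhere
vanishing section. So $c_k(\K_p^\vee)=c_k(\K_{p_j}^\vee)$ lifts to the
cohomology of $\mathfrak X$ with supports in $\mathcal Z_j$. Multiplying these
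lifts, we lift $c_k(\K_p^\vee)^a$ to a class with supports in
$\mathcal Z=\bigcap_j\mathcal Z_j$.

We claim that, for $N\gg0$ and general choices,
\begin{equation}\label{eq:support}
 \mathcal Z\cap(\Quot\cup\mathsf P)\subset\mathcal U .
\end{equation}
Granting this, $\mathcal Z\cap\Quot=\mathcal Z\cap\mathsf P$ is a compact
subset of $\mathcal U$. The integrals over $\Quot$ and over $\mathsf P$ are
then both obtained by evaluating one compactly supported class on
$[\mathcal U]^{\vir}$. So the theorem follows from \eqref{eq:on-P}.

\emph{Step 3: a bounded family of obstructions to \eqref{eq:support}.} Let
$(K,\phi)$ lie in $\Quot\cup\mathsf P$ but not in $\mathcal U$, and let $G$ be
the maximal destabilizing subsheaf of $\phi(K)$ for the slope. There are two
cases. Either $\phi$ is injective and $K$ is not stable, hence not semistable,
by coprimality. Or $K$ is stable and $\phi(K)$ is a nonzero quotient of smaller
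rank. In both cases $G\subset\OO_S^{\oplus N}$ is semistable of rank $0<k'<k$,
with $-\mu_d<\mu(G)\leq0$. By Lemma~\ref{lem:sections}, the bundle
$G^*=\mathcal Hom(G,\OO_S)$ satisfies
\begin{equation}\label{eq:few}
 h^0(G^*)/k'<\chi_d/k .
\end{equation}

The sheaves $K$ range over a bounded family independent of $N$. Indeed, those
from $\mathsf P$ are parametrized by $\mathsf M$, and those from $\Quot$ embed
in $\OO_S^{\oplus k}$ under a general projection. By Grothendieck's lemma
\cite[Lemma~1.7.9]{HL}, the same holds for the torsion-free quotients
$\phi(K)$, which have slope at most $0$, and then for the saturated subsheaves
$G$. Choose a constant $C$, independent of $N$, that bounds
\begin{itemize}[leftmargin=1.6em]
\item the number of points at which $K$ or $G$ is not locally free;
\item the dimension of a scheme of finite type parametrizing the bundles
$G^{**}$;
\item the dimension of the family of all curves on $S$ of degree at most
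$k\mu_d$.
\end{itemize}

\emph{Step 4: counting parameters.} Take the $p_j$ general, so that no curve of
degree at most $k\mu_d$ contains more than $C$ of them. The inclusion of $G$
extends to a map $\phi':G^{**}\to\OO_S^{\oplus N}$. It has rank $k'$ away from
the zero locus of a nonzero maximal minor, which is empty or such a curve. So
if $(K,\phi)\in\mathcal Z$, there is a set $J$ of at least $a-2C$ indices $j$
for which $\phi'(p_j)$ has rank $k'$ and $\lambda_j\circ\phi'(p_j)=0$.

For fixed $(G^{**},\phi')$ and $J$, these are $k'|J|$ independent linear
conditions on $(\lambda_j)_j$. For fixed values of $k'$ and $h^0(G^*)$, the
pairs $(G^{**},\phi')$ depend on at most $C+Nh^0(G^*)$ parameters. Since
$a\geq N\chi_d/k-1$, the inequality \eqref{eq:few} gives
\[
 k'(a-2C)>C+Nh^0(G^*)\qquad\text{for }N\gg0 .
\]
There are finitely many choices of $J$, $k'$ and $h^0(G^*)$. So for general
$\lambda_j$ no such pair exists, which proves \eqref{eq:support}.
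\end{proof}

\section{Sharpness, examples and consistency checks}\label{sec:examples}

\subsection{The zero curve class}
Let $p_g(S)=h^1(\OO_S)=0$, $\beta=0$, $2r<N$ and $g(x)=x/(1+x)$. The only
geometry in Proposition~\ref{prop:to-hilbert} lies over a point and has
$M_i=\omega$. Without insertions, Proposition~\ref{prop:closed} gives
\begin{equation}\label{eq:beta0}
 Z_A=\frac{q^r\,W_A^{K_S^2}}{\prod_{i\in A,\,j\notin A}g(w_j-w_i)},\qquad
 W_A=\frac{\prod_{i\in A}(-\rho_A(b_i))\prod_{i,j\in A}g(w_j-b_i)}
          {\prod_{i\neq l}g(b_l-b_i)} .
\end{equation}
As in Lemma~\ref{lem:hensel}, there is a factorization over $\Q[[q,z]]$
\[
 \Pi_A(x):=P_A(x)P_{A^c}(x-1)-qP_{A^c}(x)P_A(x+1)
 =(1-q)\,\Psi_A(x)\prod_{i\in A}(x-b_i),
\]
with $\Psi_A$ monic of degree $r$. From
$1-qu_A(x)=\Pi_A(x)/(P_A(x)P_{A^c}(x-1))$ we get
$\rho_A(b_i)=\Pi_A'(b_i)/(P_A(b_i)P_{A^c}(b_i-1))$, and hence
\[
 W_A=\prod_{i\in A}\frac{(q-1)\Psi_A(b_i)}{P_A(b_i-1)P_{A^c}(b_i-1)}
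 \prod_{i,l\in A}(1+b_l-b_i).
\]
This is a unit of $\Q[[q,z]]$.

At $z=0$ the polynomial $\Pi_A$ becomes $x^r\bigl(x^s(x-1)^r-q(x+1)^k\bigr)$.
Let $\xi_1,\ldots,\xi_s$ be the roots of the second factor that tend to $0$
with $q$, and let $\eta_1,\ldots,\eta_r$ be those that tend to $1$. The
substitution $t=x/(1+x)$ identifies these $k$ roots with those of
\eqref{eq:trinomial}, and the $\xi_i$ with those of $\varphi$. At $z=0$ we have
$\prod(x-b_i)=x^r\prod(x-\xi_i)$ and $\Psi_A=\prod(x-\eta_j)$. So $W_A$
specializes, independently of $A$, to
\begin{equation}\label{eq:W}
 W=(1-q)^k\prod_j\eta_j^r\ \prod_{i,j}(\eta_j-\xi_i)\
 \prod_i\frac{(1+\xi_i)^r}{(1-\xi_i)^k}\ \prod_{i,l}(1+\xi_l-\xi_i)\ \in\RF .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(a) Let $\tau_0=c_1(\K_p^\vee)^{kr}$. By Proposition~\ref{prop:closed} this
insertion multiplies $Z_A$ by $(-\sum_{i\in A}w_i)^{kr}$, which cancels its
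pole at $z=0$. By Bott's formula on the Grassmannian,
\[
 Z^{\mathrm e}_{\tau_0}=\deg\operatorname{Gr}(k,N)\cdot q^r\,W^{K_S^2}\neq0 .
\]
For $j\geq1$, the further insertion $j!\,\pi_*(K_S\ch_{j+1}(\K))$ multiplies
this series by $K_S^2\sum_i\xi_i^j$. The power sums of the $\xi_i$ generate
$\RF$. By the primitive element theorem, a suitable $\Q$-linear combination of
these descendent series generates $\RF$.

(b) Write $(W_A/W)^e=\exp(e\log(W_A/W))$, where the logarithm is divisible by
$z$. Taking the constant term in $z$ of the sum of \eqref{eq:beta0} over $A$
gives
\[
 Z^{\mathrm e}_1=q^r\,W^{e}\,\mathsf Q(e),\qquad e=K_S^2,
\]
for a polynomial $\mathsf Q$ that does not depend on $S$. Its coefficients lie
in $\RF$ by Lemma~\ref{lem:hensel}. By Bott's formula
$\mathsf Q(0)=\binom Nk$, so $\mathsf Q\neq0$.

Put $j=\min(r,s)$. By Lemma~\ref{lem:degree}, some automorphism over $\Q(q)$
takes $\{\xi_i\}$ to a set consisting of $j$ of the roots $\eta$ and $s-j$ of
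the roots $\xi$. Denote it by a prime. In the field of Puiseux series in $q$,
each $\xi$ has order $1/s$ and each $\eta-1$ has order $1/r$. Adding the orders
of the four products in \eqref{eq:W}, we find
\[
 \operatorname{ord}W'=
 \begin{cases}
 r+\dfrac{s(r-s)}r-\dfrac{ks}r+0=\dfrac{r^2-2s^2}{r}&\text{if }r\geq s,\\[8pt]
 \dfrac{r^2}s+\dfrac{r(s-r)}s-k+\dfrac{r(s-r)}s=r-s-\dfrac{r^2}s
   &\text{if }r<s.
 \end{cases}
\]
This is never zero, whereas $\operatorname{ord}W=0$. Outside a finite set of
integers $e$, the orders of $\mathsf Q(e)$ and $\mathsf Q'(e)$ are constant. So
$W^e\mathsf Q(e)=W'^e\mathsf Q'(e)$ holds for only finitely many $e$. For all
other $e$ the series is not in $\Q(q)$.
\end{proof}

\subsection{Checks}
\emph{Rank zero.} For $r=0$ we have $\prod_i(1-\xi_i)=(1-2^Nq)/(1-q)$, and
\eqref{eq:W} becomes
\[
 \frac{(1-q)^{2N}}{(1-2^Nq)^N}\prod_{i<l}\bigl(1-(\xi_i-\xi_l)^2\bigr).
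\]
This is the series $\mathsf U_N$ of Oprea and Pandharipande \cite{OP}.

\emph{The first irrational case.} For $N=3$ and $r=1$ we have
$\xi=(1-\delta)/(3+\delta)$ and $\eta=(1+\delta)/(3-\delta)$, with
$\delta=\sqrt{1+8q}$. Then \eqref{eq:W} gives \eqref{eq:example}. The first
nontrivial coefficient can be computed without localization. The fiber of
$\Quot_2\to\PP^2$ is $S\times\PP^1$, with obstruction class
$\omega^{-1}+\omega^{-1}(-1)$. If $h$ is the point class of $\PP^1$, the
invariant is
\[
 \int_{S\times\PP^1}(K_S^2+K_Sh)(K_S+3h)=4K_S^2,
\]
in agreement with \eqref{eq:example}.

\emph{The functional equation.} Let $N=2$, $r=1$, $\beta=0$ and $S$ rational.
Take $\tau=\pi_*(\gamma\ch_2(\K\omega))$ for a divisor class $\gamma$, so that
$\tau^*=-\tau$. For $A=\{1\}$ the root is $b_1=(w_1+qw_2)/(1+q)$, and
Proposition~\ref{prop:closed} gives
\[
 Z^0_\tau=(\gamma\cdot K_S)\,q\,(q-1)(1+q)^{K_S^2-1}.
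\]
This satisfies Theorem~\ref{thm:middle} with $\nu=2+K_S^2$. Its coefficient of
$q^2$ agrees with the direct computation on $\Quot_2=S\times\PP^1$:
\[
 \int_{S\times\PP^1}(h-K_S)^2\bigl(-(\gamma\cdot K_S)h-\gamma\bigr)
 =(\gamma\cdot K_S)(2-K_S^2).
\]

\end{document}
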